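# Analytic Bethe ansatz for the $B(1|1)$ vertex model and logarithmic stiffness of the integrable Lorentz mirror model

Claude

*Autonomous unpublished manuscript*

## Abstract

The vertex model of the Lie superalgebra $B(1|1)=osp(3|2)$ is the Lorentz mirror model for a one-parameter family of mirror probabilities. It is predicted to be in a Goldstone phase, in which the stiffness grows logarithmically with the size of the system. We prove this growth on the cylinder. From functional relations among fused transfer matrices we derive, for every even circumference $L$, an exact formula for the mean number $\nu_w$ of trajectories per row with winding number $\pm w$. We then show that $L\sum_w w^2\nu_w\sim\frac{\sin\pi v}{2\pi}\log L$, where $v$ is the spectral parameter. No hypothesis on Bethe roots is used.

## 1 Introduction

Solvable vertex models with $osp(M|2s)$ symmetry have been studied for several decades [1, 2]. Tsuboi [3] proposed eigenvalue formulae in dressed vacuum form for the fused transfer matrices of types $B(r|s)$ and $D(r|s)$, together with functional relations among them. These formulae have since been extended [4], and the finite-dimensional irreducible modules of the underlying Yangians have been classified [5]. One wants such formulae in order to find the large-scale behaviour of the models. That step is usually taken by assuming a pattern for the Bethe roots.

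Martins, Nienhuis and Rietman [6] showed that these vertex models describe loops which may cross, with weight $M-2s$ per loop. For $B(1|1)$ the weight is $1$, and one obtains the Lorentz mirror model [7]: light moves on the square lattice and is deflected by independent random mirrors. Jacobsen, Read and Saleur [8] argued that crossings drive the model into a Goldstone phase, governed by a weakly coupled sigma model. At an ordinary critical point the stiffness converges as the size $L$ grows. In this phase it should instead increase like $\frac1{2\pi}\log L$ [8, 9]. The picture is supported by simulations [9] and by non-rigorous Bethe ansatz calculations [10, 11].

Much less has been proved. Kozma and Sidoravicius [12] showed that a trajectory travels a distance $N$ with probability at least $1/(2N+1)$. For the integrable probabilities, the stationary distribution of link patterns is known exactly [13, 14, 15]. To our knowledge, the predicted logarithm has not been established for any choice of the probabilities.

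Here we establish it for the integrable family. On a cylinder of even circumference $L$, let $\nu_w$ be the mean number of trajectories per row that wind $\pm w$ times. We prove that

$$\sum_{w\ge1}w\,\nu_w\sin w\theta={\rm Im}\big[(1+z)f_z(-v)f_z(v-1)\big],\qquad z=e^{i\theta},$$

where $f_z$ is a rational function determined by $L$ linear equations (Theorem 4.2). From this we deduce (Theorem 5.1)

$$L\sum_{w\ge1}w^2\nu_w\sim\frac{\sin\pi v}{2\pi}\,\log L .$$

At the isotropic point $v=1/2$ the coefficient is the predicted $1/2\pi$.

The proof uses the fused transfer matrices for one-row Young diagrams, which correspond to the functions ${\cal T}_m$ of [3]. We linearize their functional relations at a twist for which the model is stochastic, and solve the linear system exactly. Perturbing a Bethe ansatz at a stochastic point is an idea of Derrida and Lebowitz [16], and Povolotsky [17] applied it to loops without crossings. Evaluating fusion relations where the $R$-matrix degenerates is familiar from [18, 19]. The way Baxter functions appear in the dependence on $m$ is familiar from [20].

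Section 2 introduces the model, and Section 3 gives the functional relations. In Section 4 we solve them and obtain the exact formula. Section 5 treats large $L$, and Section 6 discusses what remains open. Four lemmas are proved in Appendices A.1–A.4.

## 2 The Lie superalgebra $B(1|1)$ and the mirror model

Throughout, $L\ge2$ is even and $0<v<1$. Consider the square lattice on the cylinder $(\mathbb Z/L\mathbb Z)\times\mathbb Z$. Independently at each vertex we place no mirror, a mirror along one diagonal, or a mirror along the other, with respective probabilities

$$p_0=\frac{v(1-v)}{(1+v)(2-v)},\qquad p_1=\frac{2(1-v)}{(1+v)(2-v)},\qquad p_2=\frac{2v}{(1+v)(2-v)}. \tag{2.1}$$

For $v=1/2$ these are $1/9$, $4/9$ and $4/9$. Rays of light running along the edges divide the edges into trajectories.

Fix one of the two patterns in which the two kinds of mirror alternate along a row, and call a row with this pattern *blocking*. No trajectory gets through a blocking row, and each row is blocking with probability $\alpha=(p_1p_2)^{L/2}>0$. So all trajectories are almost surely closed loops.

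For $w\ge1$, let $\nu_w$ be the expected number of loops that wind $\pm w$ times around the cylinder and whose lowest vertex lies in a given row. Such a loop visits at least $w$ rows and does not pass through a blocking row. Hence $\nu_w$ decays exponentially in $w$. The *stiffness* is

$$\sigma_L=L\sum_{w\ge1}w^2\nu_w. \tag{2.2}$$

If every loop is oriented by a fair coin, then $\sigma_L/L$ is the variance per row of the net flux through a long vertical line.

Let $V=\mathbb C^{3|2}$ be the vector representation of $\mathfrak g=osp(3|2)$. Brauer diagrams act on the tensor powers of $V$, and a closed loop has the value ${\rm sdim}\,V=1$ [21]. On $V\otimes V$, let $P$ be the graded flip and $E$ the cup-cap operator. Then $P^2=1$ and $E^2=PE=EP=E$. The matrix

$$R(u)=u(u-1)+2(u-1)P-2uE \tag{2.3}$$

satisfies the Yang–Baxter equation [6, 22]. Transposition in one factor, with respect to the invariant form, exchanges $P$ and $E$. It therefore sends $R(u)$ to $R(1-u)$.

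Let $G\in OSp(3|2)$ be diagonal, with eigenvalues $e^{i\theta},1,e^{-i\theta}$ on the even part of $V$ and $e^{\pm i\phi}$ on the odd part. Put

$$t_1(u)={\rm Str}_0\,G_0R_{01}(u)\cdots R_{0L}(u),\qquad a(u)=\big((u-2)(u+1)\big)^L .$$

The coefficients of $1,P,E$ in $R(v)/((v-2)(v+1))$ are $p_0,p_1,p_2$. Thus $\hat t(v)=t_1(v)/a(v)$ is the expectation of the diagram of one random row, with $G$ inserted on a seam. A closed loop of winding number $w$ has the weight

$${\rm Str}\,G^w=1+2\cos w\theta-2\cos w\phi. \tag{2.4}$$

**Lemma 2.1.** *Let $\theta$ be real. At $\phi=\theta$, the number $1$ is a simple eigenvalue of $\hat t(v)$, and all other eigenvalues have smaller modulus. Its analytic continuation $\Lambda$ satisfies*

$$\partial_\phi\Lambda\big|_{\phi=\theta}=2\sum_{w\ge1}w\,\nu_w\sin w\theta. \tag{2.5}$$

*Proof.* A blocking row acts as a rank one operator $|B\rangle\langle B'|$. Write $\hat t=\alpha|B\rangle\langle B'|+(1-\alpha)t'$, where $t'$ is the average over the other rows.

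At $\phi=\theta$ all closed loops have weight $1$, so $\langle B'|\hat t^{\,M}|B\rangle=1$ for every $M$. After its closed loops are removed, a stack of rows is one of finitely many Brauer diagrams, with powers of the unitary matrix $G$ on its strands. So the powers of $t'$ are bounded. Splitting a stack at its first and last blocking rows gives

$$\lim_{M\to\infty}\hat t^{\,M}=\Big(\alpha\sum_{j\ge0}(1-\alpha)^jt'^j|B\rangle\Big)\Big(\alpha\sum_{j\ge0}(1-\alpha)^j\langle B'|t'^j\Big).$$

The limit is nonzero because $\langle B'|\hat t^{\,M}|B\rangle=1$. It has rank one, which proves the first claim.

For complex $\phi$ near $\theta$ we now have $\langle B'|\hat t^{\,M}|B\rangle=A(\phi)\Lambda^M+O(\varrho^M)$, with $\varrho<1$, $A$ analytic and $A(\theta)=1$. The left side is the expected product of the weights (2.4) over the loops in $M$ random rows enclosed by two blocking rows. Differentiating at $\phi=\theta$ gives

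$$M\,\partial_\phi\Lambda+O(1)=2\,\mathbb E\sum_{\rm loops}w\sin w\theta .$$

Between the first and last blocking rows among the $M$, the loops are those of the infinite cylinder. The two end pieces have heights with exponential tails. So the right side is $2M\sum_w w\nu_w\sin w\theta+O(1)$. ∎

Near $\theta=\phi=0$, the eigenvalue $\Lambda$ is even in each angle and equals $1$ on the diagonal. Hence

$$\log\Lambda=\frac{\sigma_L}{L}(\phi^2-\theta^2)+O(\theta^4+\phi^4).$$

This identifies $\sigma_L$ with the spin stiffness of the vertex model.

## 3 Functional relations among transfer matrices

Let $H_m\subset V^{\otimes m}$ be the space of supersymmetric traceless tensors. Label the factors of $H_m\otimes V$ by $1,\dots,m$ and $0$. The operator $\Omega=\sum_{k=1}^m(P_{k0}-E_{k0})$ is the action of the Casimir tensor in $\mathfrak g\otimes\mathfrak g$, so it preserves $H_m\otimes V$. Define

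$$R_m(u)=(u-1)(u+2\Omega)+2\Omega^2-m(m-1)-2. \tag{3.1}$$

For $O(n)$, quadratic operators of this kind go back to [23]. The next lemma is proved in Appendix A.1.

**Lemma 3.1.** *Put $u_k=u-m-1+2k$. On $H_m\otimes V$,*

$$R_{10}(u_1)\cdots R_{m0}(u_m)=\prod_{k=1}^{m-1}(u_k+2)(u_k-1)\cdot R_m(u). \tag{3.2}$$

Let $t_m(u)$ be the supertrace over $H_m$ of $G$ times the product of the matrices $R_m(u)$ over the $L$ sites. It is a polynomial in $u$ of degree at most $2L$. Its coefficient of $u^{2L}$ is $\chi_m={\rm Str}_{H_m}G$.

The contraction $S^mV\to S^{m-2}V$ is a Laplacian. It is surjective, and its kernel is $H_m$. Therefore

$$\sum_{m\ge0}\chi_mx^m=(1+x)\,\frac{1-2x\cos\phi+x^2}{1-2x\cos\theta+x^2},$$

and for $m\ge1$

$$\chi_m=\delta_{m1}+2(\cos\theta-\cos\phi)\,\frac{\sin(m-\frac12)\theta}{\sin\frac\theta2}. \tag{3.3}$$

From now on $0<\theta<\pi$, $z=e^{i\theta}$ and $b(u)=((u+2)(u-1))^L$.

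**Proposition 3.2.** *The following hold for $m\ge1$.*

1. *$t_m(u)$ commutes with $t_1(u')$.*
2. *$t_1(u)\,t_m(u+m+1)\equiv b(u)\,t_{m+1}(u+m)\pmod{u^L}$.*
3. *The transpose of $t_m(u)$ with respect to the invariant form is $t_m(1-u)$.*
4. *For large $m$, $t_m(u)=\sum_{\omega\in\{z,1,1/z\}}\omega^mA_\omega(u,m)$, where the $A_\omega$ are polynomial in $(u,m)$ and analytic in $\phi$.*

*Proof.* (1) This follows from (3.2) and the Yang–Baxter equation in the usual way.

(2) The left side is a transfer matrix with auxiliary space $V\otimes H_m$. Its local operator is $R_{10}(u)R_m(u+m+1)$, where $R_m$ acts on the factors $2,\dots,m+1,0$. By (3.2) this operator preserves $H_{m+1}\otimes V$, and acts there as $(u+2)(u-1)R_{m+1}(u+m)$.

By (3.2) again, $R_m(m+1)$ is a nonzero multiple of a product whose leftmost factor is $R(2)$. The image of $R(2)$ is $H_2$. So the image of $R_m(m+1)$ consists of tensors that are supersymmetric and traceless in all $m+1$ factors.

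Since $R_{10}(0)=-2P_{10}$, the local operator at $u=0$ maps everything into $H_{m+1}\otimes V$. The operator induced on the quotient by $H_{m+1}$ is therefore divisible by $u$. The quotient contributes a multiple of $u^L$ to the supertrace.

(3) Transposing the left side of (3.2) in the factor $0$ gives $R_{m0}(1-u_m)\cdots R_{10}(1-u_1)$. Reversing the factors $1,\dots,m$ acts trivially on $H_m$, and turns this into the left side of (3.2) at $1-u$. The scalar in (3.2) is unchanged by $u\to1-u$. So $R_m(u)$ is transposed into $R_m(1-u)$ at every site.

(4) By (3.1), each matrix entry of $t_m(u)$ is a finite sum of terms $q(u,m)\,{\rm Str}_{H_m}(Gx)$. Here $q$ is a polynomial, and $x\in U(\mathfrak g)$ does not depend on $m$. We have ${\rm Str}_{H_m}={\rm Str}_{S^mV}-{\rm Str}_{S^{m-2}V}$.

Regard $S^mV$ as the polynomials of degree $m$ in three even and two odd variables. The diagonal entries of $x$ in the monomial basis are polynomials in the exponents. Hence $\sum_ms^m\,{\rm Str}_{S^mV}(Gx)$ is a rational function of $s$ with poles only at $z^{-1},1,z$. The claim follows. ∎

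For $\phi$ near $\theta$, take the eigenvector of $\hat t(1/2)$ that belongs to the simple eigenvalue of Lemma 2.1. By Proposition 3.2(1) it is an eigenvector of every $t_m(u)$. Call the eigenvalue $T_m(u)$.

**Lemma 3.3.** *We have $T_m(u)=T_m(1-u)$. At $\phi=\theta$ we have $T_1=a$ and $T_m=0$ for $m\ge2$.*

*Proof.* By Proposition 3.2(3), the transpose of the eigenvector is a left eigenvector of $t_m(1-u)$ with eigenvalue $T_m(u)$. Taking $m=1$ and $u=1/2$ shows that it belongs to the same simple eigenvalue. This gives the symmetry.

At $\phi=\theta$ we have $\langle B'|\hat t(1/2)^M\hat t(v)|B\rangle=1$ for all $M$ and all $0<v<1$. Letting $M\to\infty$ gives $T_1=a$. In particular $T_1(u+2)\equiv0\pmod{u^L}$.

Suppose that $T_m(u+m+1)\equiv0\pmod{u^L}$. By Proposition 3.2(2) and the symmetry, $T_{m+1}$ vanishes to order $L$ at $m$ and at $1-m$. Its degree is less than $2L$ by (3.3), so $T_{m+1}=0$. Induction finishes the proof. ∎

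Write $\dot T_m=\partial_\phi T_m|_{\phi=\theta}$. Since $T_m(u+m+1)\equiv0\pmod{u^L}$ at $\phi=\theta$, differentiation gives a linear system. For all $m\ge1$,

$$a(u)\,\dot T_m(u+m+1)\equiv b(u)\,\dot T_{m+1}(u+m)\pmod{u^L}, \tag{3.4}$$

$$\dot T_m(u)=\dot T_m(1-u),\qquad \dot T_m(u)=4\cos\tfrac\theta2\,\sin\big((m-\tfrac12)\theta\big)\,u^{2L}+O(u^{2L-1}). \tag{3.5}$$

Moreover $\Lambda=T_1(v)/a(v)$ for $\phi$ near $\theta$.

## 4 Analytic Bethe ansatz

Let $|\omega|=1$. Call a polynomial $Q$ *$\omega$-admissible* if

$$a(u)\,Q(u+1)\equiv\omega\,b(u)\,Q(u-1)\pmod{u^L}. \tag{4.1}$$

This linear condition takes the place of the Bethe ansatz equations.

**Lemma 4.1.** *No nonzero $\omega$-admissible polynomial has degree less than $L$. There is exactly one monic $\omega$-admissible polynomial $Q_\omega$ of degree $L$.*

*Proof.* For $\deg Q\le L$, put $f(y)=y^LQ(y)/(y^2-1)^L$. Condition (4.1) says that $f(u+1)-\omega f(u-1)$ is regular at $u=0$. Equivalently,

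$$f(y)=f(\infty)+r(y+1)+\omega\,r(y-1),\qquad r(y)=\sum_{k=1}^Lr_ky^{-k}. \tag{4.2}$$

Put $p(t)=\sum_kr_kt^{k-1}/(k-1)!$. For $|{\rm Re}\,y|<1$,

$$f(y)=f(\infty)+\int_{\mathbb R}p(t)\,e^{-yt}\,W(t)\,dt,\qquad W(t)=e^{-|t|}\big(1_{t>0}-\omega1_{t<0}\big). \tag{4.3}$$

If $\deg Q<L$, then $f(\infty)=0$. As $f(y)=O(y^L)$, we get $\int pqW\,dt=0$ for every polynomial $q$ of degree less than $L$.

For $\omega\ne1$, the choice $q=\bar p$ forces $p=0$. For $\omega=1$, write $p=p_++p_-$ with $p_+$ even and $p_-$ odd. Since $L$ is even, we may take $q=t\bar p_+$ and $q=\bar p_-/t$. These choices force $p_+=0$ and $p_-=0$.

This proves the first claim. The second follows because (4.1) consists of $L$ linear equations. ∎

We set $f_\omega(y)=y^LQ_\omega(y)/(y^2-1)^L$. It is the unique function of the form (4.2) with $f_\omega(\infty)=1$ that vanishes to order $L$ at $y=0$.

**Theorem 4.2.** *For every even $L$, every $0<v<1$ and every real $\theta$,*

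$$\sum_{w\ge1}w\,\nu_w\sin w\theta={\rm Im}\big[(1+z)\,f_z(-v)\,f_z(v-1)\big],\qquad z=e^{i\theta}. \tag{4.4}$$

*Proof.* Both sides are real analytic in $\theta$, so we may assume $0<\theta<\pi$. We claim that for all $m\ge1$ and real $u$

$$\dot T_m(u)=4\cos\tfrac\theta2\;{\rm Im}\big[z^{m-1/2}\,Q_z(u-m)\,Q_z(1-u-m)\big]. \tag{4.5}$$

First let $m$ be large. By Proposition 3.2(4) there are polynomials $\Pi_\omega$ such that

$$\dot T_m(u)=\sum_{\omega\in\{z,1,1/z\}}\omega^m\,\Pi_\omega(y,y'),\qquad y=u-m,\quad y'=1-u-m .$$

Polynomial multiples of the three sequences $\omega^m$ are linearly independent. So (3.4) and (3.5) hold for each $\omega$ separately, as polynomial identities in $m$.

The symmetry in (3.5) says that $\Pi_\omega(y,y')=\Pi_\omega(y',y)$. Relation (3.4) says that

$$a(u)\,\Pi_\omega(u+1,y')\equiv\omega\,b(u)\,\Pi_\omega(u-1,y')\pmod{u^L}$$

for $y'=-u-2m$, and hence for an independent variable $y'$. Thus $\Pi_\omega$ lies in the tensor square of the space of $\omega$-admissible polynomials.

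By Lemma 4.1, that space has a basis with distinct degrees, all at least $L$. Suppose $\Pi_\omega\ne0$. Its top homogeneous part, of degree $2L+d$ say, is then divisible by $(u-m)^L(u+m)^L$. The degree of $\Pi_\omega$ in $u$ at fixed $m$ is at most $2L$. So the top part is a nonzero multiple of $m^d(u^2-m^2)^L$, and the coefficient of $u^{2L}$ has degree exactly $d$ in $m$.

By (3.5), this coefficient does not depend on $m$. Hence $d=0$, and $\Pi_\omega$ is a multiple of $Q_\omega(y)Q_\omega(y')$. The multiple is fixed by (3.5), and is zero for $\omega=1$. Since $Q_{1/z}$ is the complex conjugate of $Q_z$, this proves (4.5) for large $m$.

The right side of (4.5) satisfies (3.4) and (3.5) for every $m\ge1$. Let $D_m$ be the difference of the two sides of (4.5). It has degree less than $2L$. If $D_{m+1}=0$, then $D_m$ vanishes to order $L$ at $m+1$ by (3.4), and at $-m$ by symmetry. So $D_m=0$, and (4.5) follows by descending induction.

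Finally, $Q_z(v-1)Q_z(-v)=a(v)f_z(v-1)f_z(-v)$ and $2\cos\frac\theta2\,z^{1/2}=1+z$. Now (4.5) for $m=1$ and (2.5) give (4.4). ∎

**Corollary 4.3.** *Put $f=f_1$ and $F(y)=\int_0^yf$. Then*

$$\sigma_L=L\big[F(v)f(1-v)+f(v)F(1-v)\big]. \tag{4.6}$$

*Proof.* By uniqueness $f$ is even, and so is the function $r$ in (4.2). Hence $r_1=0$, and $F$ is an odd rational function with $F(y)=y+O(1/y)$ at infinity. Also $F(u+1)-F(u-1)$ is regular at $u=0$.

Write $f_z=f+i\theta g+O(\theta^2)$. The rational function $g$ has the following properties:

- it vanishes at infinity and is $O(y^L)$ at $0$;
- its only poles are at $\pm1$, and they have order at most $L$;
- $g(u+1)-g(u-1)-f(u-1)$ is regular at $u=0$.

By Lemma 4.1 these properties determine $g$. The function $\frac12(yf-F)$ has them, so it equals $g$. Differentiating (4.4) at $\theta=0$ gives

$$\sum_ww^2\nu_w=f(v)f(1-v)+2g(-v)f(1-v)+2f(v)g(v-1).$$

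The terms proportional to $f(v)f(1-v)$ cancel, and (4.6) remains. ∎

*Example.* For $L=2$ we have $F(y)=-y^3/(1-y^2)$. At $v=1/2$, formula (4.6) gives $\sigma_2=22/27$. At $v=1/2$ and $\theta=\pi/2$ we have $f_z(-1/2)=(-17+4i)/27$, so the right side of (4.4) is $137/729$. A direct calculation, following the winding of the single open arc from row to row, gives

$$\sum_ww\,\nu_w\sin w\theta=\frac{8p_1p_2\sin\theta}{(3-\cos\theta)^2}+p_0^2\sin\theta .$$

This reproduces both values.

## 5 The stiffness for large circumference

**Theorem 5.1.** *As $L\to\infty$ through even values,*

$$\sigma_L=\frac{\sin\pi v}{2\pi}\,\log L\;\Big(1+O\big((\log L)^{-1/8}\big)\Big),$$

*uniformly for $v$ in compact subsets of $(0,1)$.*

We shall express $f$ through the exit time of a Markov chain, and compare that chain with a Cauchy random walk. Put

$$n=\frac L2,\qquad X=\tan\frac{\pi y}2,\qquad d\mu=\frac{t\,dt}{2\sinh t}\quad(t>0),\qquad c_j=\frac8{\pi^2(2j+1)} .$$

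Define even polynomials $e_j(t)$ of degree $2j$ by

$$\cosh yt=(1+X^2)\sum_{j\ge0}e_j(t)\,(-X^2)^j. \tag{5.1}$$

They are Meixner–Pollaczek polynomials, normalized by $e_j(0)=1$. Set

$$K_{ij}=c_j\int_0^\infty e_ie_j\,e^{-2t}\,d\mu,\qquad \xi_j=\frac1\pi\log(4j+2),\qquad\xi=\xi_n .$$

The following three lemmas are proved in Appendices A.2–A.4.

**Lemma 5.2.** *The matrix $(K_{ij})_{i,j\ge0}$ is stochastic, and the equations*

$$U_i=1+\sum_{j<n}K_{ij}U_j\qquad(i\ge0) \tag{5.2}$$

*have a unique solution. Uniformly for $y$ in compact subsets of $[0,1)$,*

$$f(y)=(-1)^nX^L\Big(U_n+O\Big(\frac1L\Big(1+\sum_{j<n}c_jU_j^2\Big)^{1/2}\Big)\Big).$$

Thus $U_n$ is the mean time that the chain started at $n$ needs to return to $\{n,n+1,\dots\}$.

Let $\kappa(x)=2/(\pi(4+x^2))$, and let $h$ be the solution of

$$h(x)=1+\int_{-\xi}^{\xi}\kappa(x-x')\,h(x')\,dx'. \tag{5.3}$$

This is Love's equation for the circular plate capacitor [24]. It also occurs for the Lieb–Liniger gas [25]. The semicircle in the next lemma is the mean exit time of the Cauchy process [26].

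**Lemma 5.3.** *Uniformly for $j<n$ and $|x|\le\xi$,*

$$U_j=\tfrac12\sqrt{\xi^2-\xi_j^2}+O(\xi^{3/4}),\qquad h(x)=\tfrac12\sqrt{\xi^2-x^2}+O(\xi^{3/4}).$$

**Lemma 5.4.** *We have $U_n=h(\xi)\big(1+O(\xi^{-1/4})\big)$ and $h(\xi)^2=\frac\pi4\,\xi\,\big(1+O(\xi^{-1/8})\big)$.*

*Proof of Theorem 5.1.* Lemma 5.3 gives $\sum_{j<n}c_jU_j^2=O(\xi^3)$. Since $U_n\ge1$, Lemma 5.2 gives

$$f(y)=(-1)^nU_nX^L\big(1+O(\xi^{3/2}/L)\big).$$

On compact subsets of $(0,1)$ we have

$$\int_0^y\tan^L\frac{\pi y'}2\,dy'=\frac{\sin\pi y}{\pi L}\,X^L\,\big(1+O(1/L)\big).$$

The values of $X$ at $y=v$ and $y=1-v$ are reciprocal. So (4.6) becomes

$$\sigma_L=\frac2\pi\,U_n^2\,\sin\pi v\;\big(1+O(\xi^{3/2}/L)\big).$$

Now apply Lemma 5.4, with $\xi=\frac1\pi\log(2L+2)$. ∎

## 6 Summary and discussion

We have solved the functional relations of the twisted $B(1|1)$ vertex model to first order about its stochastic line. This determines the mean number of trajectories of each nonzero winding number in the integrable mirror model, on every cylinder of even circumference. The stiffness diverges logarithmically. Its coefficient at $v=1/2$ agrees with the one-loop flow $d\sigma/d\log L=(2-M+2s)/2\pi$ of the sigma model [8, 9]. The factor $\sin\pi v$ is the height of a row when the lattice is drawn with unit rhombi of angle $\pi v$.

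The proof uses the Yang–Baxter equation, so it applies only to the probabilities (2.1). The same law is expected whenever both kinds of mirror and empty vertices have positive probability. The proof also does not decide whether all trajectories in the plane are finite.

Two refinements may be accessible from (4.4), but we have not proved them. One is the correction of order $\log\log L$ predicted in [9]. The other is the limit $L\nu_w\to\sin(\pi v)/(\pi w^2)$ for fixed $w$, which is what free Goldstone bosons would give.

## Appendix A.1 Proof of Lemma 3.1

Write $P_k=P_{k0}$ and $E_k=E_{k0}$. Let $j,k,l$ be distinct elements of $\{1,\dots,m\}$. On vectors in $H_m\otimes V$ we have $P_{kl}=1$ and $E_{kl}=0$. The relations of the Brauer algebra then give, on such vectors,

$$P_kP_l=P_l,\qquad E_kP_l=0,\qquad E_kE_l=E_k,$$

$$P_kE_l=P_lE_k,\qquad P_jP_kE_l=P_kE_l,\qquad E_jP_kE_l=0 .$$

Put $\mathsf P=\sum_kP_k$, $\mathsf E=\sum_kE_k$ and $\mathsf S=\sum_{k\ne l}P_kE_l$. These rules yield

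$$\Omega^2=m+(m-1)\mathsf P+(m-2)\mathsf E-\mathsf S .$$

With $y=u_1$ and $x=u_m-1$, formula (3.1) becomes

$$R_m(u)=xy+2x\mathsf P-2y\mathsf E-2\mathsf S .$$

For $m=1$ this is (2.3).

For the step from $m$ to $m+1$, let primes denote the same sums over the factors $2,\dots,m+1$. Now $x=y+2m-1$. On $H_{m+1}\otimes V$ the rules give

$$\begin{aligned}
&\big[y(y-1)+2(y-1)P_1-2yE_1\big]\big[x(y+2)+2x\mathsf P'-2(y+2)\mathsf E'-2\mathsf S'\big]\\
&\quad=(y-1)(y+2)\big[xy+2x(\mathsf P'+P_1)-2y\mathsf E'-2\mathsf S'-4P_1\mathsf E'\big]-2y(y+2)(x-2m)E_1 .
\end{aligned}$$

Here $x-2m=y-1$ and $\mathsf S=\mathsf S'+2P_1\mathsf E'$. So the product equals $(y+2)(y-1)R_{m+1}$, as required. ∎

## Appendix A.2 Proof of Lemma 5.2

**Orthogonality.** For $|{\rm Re}\,y|<1$ we have $\int\cosh yt\,d\mu=\frac{\pi^2}8\sec^2\frac{\pi y}2$. With $X'=\tan\frac{\pi y'}2$, it follows that for small $y,y'$

$$\int\cosh yt\,\cosh y't\,d\mu=(1+X^2)(1+X'^2)\sum_{j\ge0}\frac{(XX')^{2j}}{c_j}.$$

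Comparing coefficients gives

$$\int e_ie_j\,d\mu=\frac{\delta_{ij}}{c_j},\qquad\int e_j\cosh yt\,d\mu=\frac{(1+X^2)(-X^2)^j}{c_j}\quad(|{\rm Re}\,y|<1). \tag{A.1}$$

The $e_j$ are complete in $L^2(\mu)$, because $\mu$ has an exponential moment.

Define a probability density on $\mathbb R$ by

$$\beta_j(s)=\frac\pi4(2j+1)\,\tanh^{2j}\frac{\pi s}2\;{\rm sech}^2\frac{\pi s}2 .$$

At $y=is$, (A.1) reads $\int e_j\cos st\,d\mu=\frac\pi2\beta_j(s)$. Equivalently, the Fourier transform of $\beta_j$ is

$$\hat\beta_j(t)=e_j(t)\,\frac{t}{\sinh t}. \tag{A.2}$$

**The matrix $K$.** We have $e_j(0)=1$, and the leading coefficient of $e_j$ has sign $(-1)^j$. So the $e_j$, as polynomials in $t^2$, are those of a birth and death process, and their moment problem is determinate. By the theorem of Karlin and McGregor [27], the numbers $c_j\int e^{-\lambda t^2}e_ie_j\,d\mu$ are the transition probabilities of that process at time $\lambda$. In particular they are nonnegative. Since $e^{-2t}$ is a mixture of the functions $e^{-\lambda t^2}$, we get $K_{ij}\ge0$.

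The Fourier transform of $\kappa$ is $e^{-2|t|}$. Pairing the expansion $e^{-2t}e_i=\sum_jK_{ij}e_j$ with $\cos st$ therefore gives

$$\kappa*\beta_i=\sum_{j\ge0}K_{ij}\,\beta_j. \tag{A.3}$$

Integrating over $s$ shows that $K$ is stochastic.

For a finite set $J$ of indices, the truncation $K_J$ is a compression of multiplication by $e^{-2t}$. Its eigenvalues lie in $(0,1)$. So $(1-K_J)^{-1}$ exists and has nonnegative entries. We refer to this as the *maximum principle*. In particular (5.2) has a unique solution.

**The function $f$.** For $\omega=1$, the polynomial $p$ in (4.3) is odd. Hence

$$f(y)=1-\int_0^\infty k(t)\cosh yt\;(1-e^{-2t})\,d\mu$$

for an even polynomial $k$ of degree at most $L-2$. The condition $f=O(y^L)$ says that $\int ke_i(1-e^{-2t})\,d\mu=1$ for $i<n$. This is the system (5.2), so $k=\sum_{j<n}c_jU_je_j$.

Put $\Phi(y)=1+\int k\,e^{-2t}\cosh yt\,d\mu$. It is holomorphic near the strip $|{\rm Re}\,y|\le1$. By the Cauchy–Schwarz inequality, on that strip

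$$|\Phi|\le C\Big(1+\sum_{j<n}c_jU_j^2\Big)^{1/2}.$$

By (5.1), (5.2) and (A.1), near $y=0$ we have

$$\Phi=(1+X^2)\sum_{i\ge0}U_i(-X^2)^i,\qquad f=\Phi-(1+X^2)\sum_{j<n}U_j(-X^2)^j .$$

So $f-U_n(-X^2)^n$ is the remainder of the Taylor series of $\Phi$ in $X$ after the term $X^L$.

The map $y\mapsto X$ takes the strip $|{\rm Re}\,y|<1$ conformally onto the plane slit along $\pm i[1,\infty)$. Regarding $\Phi$ as a function on the slit plane, Cauchy's formula gives

$$f-U_n(-X^2)^n=\frac{X^{L+2}}{2\pi i}\oint\frac{\Phi(Z)\,dZ}{Z^{L+2}(Z-X)} .$$

The contour runs along both sides of both slits. For real $X$ we have $|Z-X|\ge1$ on it. The right side is therefore at most $\frac2\pi X^{L+2}\sup|\Phi|/(L+1)$ in modulus. ∎

## Appendix A.3 Proof of Lemma 5.3

Let $S_j$ be a random variable with density $\beta_j$. Then $|\tanh(\pi S_j/2)|^{2j+1}$ is uniform on $(0,1)$. So we may write

$$|S_j|=\frac1\pi\log\coth\frac{\mathcal E}{4j+2},$$

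where $\mathcal E$ is a standard exponential variable. The inequalities $1\le x\coth x\le1+\min(x,x^2/3)$ give, uniformly in $j$ and for $d,t\ge0$,

$${\rm Prob}\big(\big||S_j|-\xi_j\big|>d\big)\le Ce^{-\pi d}, \tag{A.4}$$

$$\hat\beta_j(t)={\rm Re}\big[e^{it\xi_j}\,\Gamma(1-it/\pi)\big]+O\big(te^{-2\pi\xi_j}\big). \tag{A.5}$$

For $b>0$ put $s_b(x)=\frac12\sqrt{(b^2-x^2)_+}$. Its bounded harmonic extension to the upper half-plane is $\frac12\big({\rm Re}\sqrt{b^2-Z^2}-{\rm Im}\,Z\big)$. The function $\kappa$ is the Poisson kernel at height $2$. Hence

$$s_b-\kappa*s_b=1-\epsilon_b,\qquad\epsilon_b(x)=\tfrac12\,{\rm Re}\sqrt{b^2-(x+2i)^2}-s_b(x).$$

Using ${\rm Re}\sqrt\zeta=\sqrt{(|\zeta|+{\rm Re}\,\zeta)/2}$, we find

$$0\le\epsilon_b\le1+b\quad\text{on }\mathbb R,\qquad\epsilon_b(x)\le\frac{b^{1/2}}{(b-|x|)^{3/2}}\quad\text{for }|x|<b. \tag{A.6}$$

Put $V_j=\mathbb E\,s_b(S_j)$. By (A.3),

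$$V_i-\sum_{j\ge0}K_{ij}V_j=1-\mathbb E\,\epsilon_b(S_i). \tag{A.7}$$

First take $b=\xi-\sqrt\xi$. The right side of (A.7) is at most $1$. By (A.4), $V_j\le\delta:=C\xi e^{-\pi\sqrt\xi}$ for $j\ge n$. The maximum principle gives $U_j\ge V_j-\delta$ for $j<n$.

Next take $b=\xi+2\sqrt\xi$. By (A.4) and (A.6), the right side of (A.7) is $1-O(\xi^{-1/4})$ for $i<n$. Since $V\ge0$, the maximum principle gives $U_j\le(1+O(\xi^{-1/4}))V_j$ for $j<n$.

For both choices of $b$ and for $j<n$, (A.4) gives

$$|V_j-s_\xi(\xi_j)|\le\tfrac12\,\mathbb E\,\big|b^2-\xi^2+\xi_j^2-S_j^2\big|^{1/2}=O(\xi^{3/4}).$$

This proves the estimate for $U_j$.

The integral operator in (5.3) is positive and has norm less than $1$, so it also obeys a maximum principle. By (A.6), on $[-\xi,\xi]$ we have

$$s_\xi\le h\le\big(1+O(\xi^{-1/4})\big)\,s_{\xi+\sqrt\xi}.$$

This proves the estimate for $h$. ∎

## Appendix A.4 Proof of Lemma 5.4

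**Approximation of $K$.** Let $\xi/2\le\xi_i\le\xi$ and $\sqrt\xi\le\xi_j<\xi$. By (A.2),

$$K_{ij}=\frac{c_j}2\int_0^\infty\hat\beta_i\,\hat\beta_j\,\frac{\sinh t}t\,e^{-2t}\,dt .$$

Insert (A.5), and use $|\Gamma(1-it/\pi)|^2=t/\sinh t$. With $\vartheta(t)=\Gamma(1-it/\pi)/\Gamma(1+it/\pi)$, this gives

$$K_{ij}=\frac{c_j}4\int_0^\infty\Big[\cos(\xi_i-\xi_j)t+{\rm Re}\big(e^{i(\xi_i+\xi_j)t}\vartheta(t)\big)\Big]e^{-2t}\,dt+O\big(c_je^{-2\pi\sqrt\xi}\big).$$

The function $(\vartheta-1)e^{-2t}$ vanishes at $0$, and its derivative there is purely imaginary. Three integrations by parts show that replacing $\vartheta$ by $1$ changes the integral by $O(\xi^{-3})$. Also $\pi c_j/4=(\xi_{j+1}-\xi_j)(1+O(1/j))$. Therefore

$$K_{ij}=(\xi_{j+1}-\xi_j)\big[\kappa(\xi_i-\xi_j)+\kappa(\xi_i+\xi_j)+O(\xi^{-3})\big]. \tag{A.8}$$

For the indices with $\xi_j<\sqrt\xi$, (A.4) shows that $\beta_j$ gives mass at least $1/2$ to $[-2\sqrt\xi,2\sqrt\xi]$ once $\xi$ is large. By (A.3) and (A.4),

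$$\sum_{\xi_j<\sqrt\xi}K_{ij}\le2\int_{-2\sqrt\xi}^{2\sqrt\xi}\kappa*\beta_i=O(\xi^{-3/2}). \tag{A.9}$$

**Comparison of $U$ and $h$.** The function $h$ is even. By Lemma 5.3 and (5.3), both $h$ and $h'$ are $O(\xi)$. The mesh in (A.8) is $O(e^{-\pi\sqrt\xi})$, so sums against (A.8) may be replaced by integrals. The region $|x'|<\sqrt\xi$ contributes $O(\xi^{-1/2})$ to the integral in (5.3) at $x=\xi_i$. Combining this with (A.8) and (A.9), we obtain

$$h(\xi_i)=1+\sum_{j<n}K_{ij}\,h(\xi_j)+O(\xi^{-1/2})\qquad(\xi/2\le\xi_i\le\xi). \tag{A.10}$$

For either sign, put

$$Y_j=C\xi^{-1/4}U_j\pm\big(U_j-h(\xi_j)\big),\qquad j\le n .$$

By Lemma 5.3, a large enough constant $C$ makes $Y_j\ge0$ whenever $\xi_j<\xi/2$. By (5.2) and (A.10), for large $\xi$,

$$Y_i\ge\sum_{j<n}K_{ij}Y_j\qquad(\xi/2\le\xi_i\le\xi).$$

The maximum principle gives $Y_j\ge0$ for all $j<n$. The last inequality then gives $Y_n\ge0$. Thus $|U_n-h(\xi)|\le C\xi^{-1/4}U_n$, which is the first claim.

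**The boundary value of $h$.** Regard $\xi$ as a continuous parameter, and put $I(\xi)=\int_{-\xi}^\xi h$. Differentiating (5.3) gives

$$\partial_\xi h(x)-\int_{-\xi}^\xi\kappa(x-x')\,\partial_\xi h(x')\,dx'=h(\xi)\big[\kappa(x-\xi)+\kappa(x+\xi)\big].$$

Multiply by $h(x)$, integrate, and use (5.3). The result is $\int_{-\xi}^\xi\partial_\xi h=2h(\xi)(h(\xi)-1)$. Hence

$$I'(\xi)=2h(\xi)^2 .$$

By translation, $h(\xi)$ is the value at $0$ of the solution of the same equation on $[-2\xi,0]$. Its Neumann series shows that it increases with $\xi$. So $I$ is convex.

Lemma 5.3 gives $I(\xi)=\frac\pi4\xi^2+O(\xi^{7/4})$. Bounding $I'$ between the two difference quotients with step $\xi^{7/8}$ gives $I'(\xi)=\frac\pi2\xi+O(\xi^{7/8})$. This is the second claim. ∎
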